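\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\FZ}{\mathrm{FZ}}
\newcommand{\IFZ}{\mathcal{I}_g^{\mathrm{FZ}}}
\newcommand{\IRW}{\mathcal{I}_g^{\mathrm{RW}}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
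\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Sp}{\mathrm{Sp}}

\title{The Faber--Zagier conjecture for high-dimensional manifold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Miller--Morita--Mumford classes $\kappa_i$ of smooth bundles with fiber $\#_g S^d\times S^d$, for odd $d$. For every $g\geq 2$ and all sufficiently large $d$, we determine all polynomial relations among these classes: they are exactly the Faber--Zagier relations. For $d=1$ the corresponding statement is an open conjecture about the moduli space of curves.

It follows that the ring generated by the $\kappa_i$ has the vanishing, socle and generation properties that Faber predicted for curves, and that it fails Poincar\'e duality in genus $24$. The proof constructs bundles far outside the range of homological stability, by solving the equations imposed by the family signature theorem and then applying obstruction theory.
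\end{abstract}

\maketitle

\section{Introduction}

Fix an odd integer $d$ and an integer $g\geq2$, and write $W=W_g^{2d}=\#_g S^d\times S^d$ and $\chi=2-2g$. Cohomology has rational coefficients, and diffeomorphisms preserve the orientation. If $\pi\colon E\to X$ is a smooth bundle with fiber $W$ and $e\in H^{2d}(E)$ is the Euler class of its vertical tangent bundle, the \emph{Miller--Morita--Mumford classes} are
\[
\kappa_i=\pi_!(e^{i+1})\in H^{2di}(X).
\]
We say that $\kappa_i$ has \emph{weight} $i$, and we put $\kappa_0=\chi$ and $\kappa_{-1}=0$. The universal bundle gives a ring homomorphism
\[
\cK_d\colon \QQ[\kappa]:=\QQ[\kappa_1,\kappa_2,\dots]\longrightarrow H^*(B\Diff W_g^{2d}).
\]

For $d=1$, the image is the tautological cohomology ring of the moduli space of curves $\mathcal M_g$. Faber and Zagier wrote down an explicit ideal $\IFZ\subset\QQ[\kappa]$, recalled in Section~\ref{sec:FZ}, which conjecturally contains every tautological relation on $\mathcal M_g$. Grigoriev \cite[\S5.6]{Gr} showed that an ideal $\IRW$ of relations found by Randal-Williams \cite{RW12} for surfaces lies in $\ker\cK_d$ for every odd $d$. This raises two questions. What is the kernel in high dimensions, and how closely is it tied to curves? Our main result answers both when $d$ is large.

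\begin{theorem}\label{thm:main}
For every $g\geq2$ there is an integer $d_0(g)$ such that, for all odd $d\geq d_0(g)$,
\[
\ker\cK_d=\IFZ=\IRW.
\]
\end{theorem}

One inclusion needs no assumption on $d$.

\begin{proposition}\label{pro:relations}
For all odd $d$ and all $g\geq2$, we have $\IFZ\subset\IRW\subset\ker\cK_d$.
\end{proposition}

The substance of Theorem~\ref{thm:main} is the opposite inclusion, which says that certain characteristic classes do not vanish. We do not make $d_0(g)$ explicit, and we do not know whether the theorem holds for every odd $d\geq3$. We also do not determine the relations involving Pontryagin classes, although those classes are essential to the proof.

\subsection{The structure of the ring and homological stability}

Theorem~\ref{thm:main} settles the high-dimensional analogue of each part of Faber's conjectures \cite{Faber}.

\begin{corollary}\label{cor:faber}
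Let $d\geq d_0(g)$ be odd, and let $R$ be the image of $\cK_d$.
\begin{enumerate}
\item The ring $R$ vanishes in weights above $g-2$ and is one-dimensional in weight $g-2$. There the monomials satisfy the same proportionalities as for surfaces. In particular,
\[
\kappa_1^{g-2}=(-1)^{g-1}\,\frac{2^{2g-5}\,((g-2)!)^2}{g-1}\,\kappa_{g-2}\neq0 .
\]
\item It is generated by $\kappa_1,\dots,\kappa_{\lfloor g/3\rfloor}$, with no relations in weights at most $g/3$.
\item It surjects onto the tautological ring of $\mathcal M_g$. This map is an isomorphism exactly when the Faber--Zagier conjecture holds in genus $g$.
\item It satisfies Poincar\'e duality for $g\leq23$, and does not for $g=24$.
\end{enumerate}
\end{corollary}

The known sources of non-zero classes do not reach this ring. The stability theorems of Galatius and Randal-Williams \cite{GRW14,GRW18}, including Sierra's improved range \cite{Sierra}, apply in degrees below $g$. They say nothing even about $\kappa_1$ once $2d>g$. Galatius, Grigoriev and Randal-Williams \cite{GGRW} used Lie group actions to compute the full tautological ring of $W$ modulo nilpotent elements, but the $\kappa_i$ are all nilpotent.

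\subsection{Comparison with surface bundles and earlier methods}

Pandharipande and Pixton \cite{PP} proved that the Faber--Zagier relations hold on $\mathcal M_g$. Their completeness is known for $g\leq23$ and, by recent work of Pixton \cite{Pixton}, for $g=25$. It is open for $g=24$ and for $g\geq26$. Theorem~\ref{thm:main} shows that an additional relation on $\mathcal M_g$ would be a low-dimensional phenomenon: no argument valid for every odd $d$ can produce one.

The use of symplectic invariant theory to obtain relations is due to Morita \cite{Morita03}, building on Kawazumi--Morita \cite{KM} and Garoufalidis--Nakamura \cite{GN}. Our universal algebra $A$ in Section~\ref{sec:invariants} is a form of theirs; see also \cite{PTY}. Morita \cite{Morita06} conjectured that its invariants inject into $H^*(\mathcal M_g)$, and Theorem~\ref{thm:main} is a high-dimensional version of that conjecture too. Relations of this kind were compared with Faber's by computer in low genus \cite{RW12,Yin}. We need the comparison in every genus, and include a proof in Appendix~\ref{sec:airy}.

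Randal-Williams \cite{RW18} and Prigge \cite{Prigge} studied tautological rings through the fiberwise cohomology algebra together with the family signature theorem. We use the same two constraints in the opposite direction, to build bundles. The main topological inputs are the calculations of Berglund--Madsen \cite{BM} and the discovery of Kupers and Randal-Williams \cite{KRWdisc,KRWlie} that the relevant unstable homotopy groups lie in narrow bands of degrees.

\subsection{Outline of the paper}

Section~\ref{sec:defs} states the main technical result, Theorem~\ref{thm:realize}, which realizes algebraic data by smooth bundles. It then deduces Theorem~\ref{thm:main}. Sections~\ref{sec:obstruction} and~\ref{sec:smoothing} prove Theorem~\ref{thm:realize}. Section~\ref{sec:invariants} proves Proposition~\ref{pro:relations} and constructs the universal algebra. Section~\ref{sec:signature} solves the signature equations over an extension of that algebra. Appendix~\ref{sec:airy} identifies the relations of invariant theory with those of Faber and Zagier.

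\section{Definitions and the main technical result}\label{sec:defs}

\subsection{The Faber--Zagier ideal}\label{sec:FZ}

Take variables $z_j$ indexed by the positive integers $j\not\equiv2\pmod3$, and put
\[
\alpha(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}\,t^i,\qquad
\beta(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}\,\frac{6i+1}{6i-1}\,t^i,
\]
\[
\Psi(t,z)=\Big(1+\sum_{a\geq1}t^az_{3a}\Big)\alpha(t)+\Big(\sum_{a\geq0}t^az_{3a+1}\Big)\beta(t).
\]
Let $\gamma$ be obtained from $\log\Psi$ by replacing each $t^r$ by $\kappa_rt^r$. For a partition $\sigma$ with no part congruent to $2$ modulo $3$, let $\FZ(r,\sigma)$ be the coefficient of $t^rz^\sigma$ in $\exp\gamma$. Then $\IFZ$ is the span of those $\FZ(r,\sigma)$ for which
\begin{equation}\label{eq:FZrange}
g-1+|\sigma|-3r\quad\text{is negative and even}.
\end{equation}
This is the ideal of \cite{PP}, after the substitution $\kappa_i\mapsto(-1)^{i+1}\kappa_i$ that converts between the topological and algebro-geometric conventions. For example, when $g=4$, the element $\FZ(2,(1))$ is $6480\,(3\kappa_1^2+32\kappa_2)$. This agrees with the relation in \cite[\S5.6]{Gr}.

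\begin{fact}\label{fact:vanishing}
The ring $\QQ[\kappa]/\IFZ$ vanishes in weights above $g-2$, and has dimension at most one in weight $g-2$.
\end{fact}

Pandharipande, Pixton and Zvonkine \cite{PPZ} deduce these bounds from the $4$-spin relations. Janda \cite{Janda} shows that those relations follow from Pixton's, which restrict to the Faber--Zagier relations on $\mathcal M_g$.

\subsection{Deformations of the cohomology ring}

Let $B$ be a non-negatively graded commutative algebra with $B^0=\QQ$.

\begin{definition}
A \emph{deformation over $B$} is a graded commutative $B$-algebra $F$, free as a $B$-module, together with an isomorphism $F/B^{>0}F\cong H^*(W)$.
\end{definition}

There is a unique $B$-linear map $\int\colon F\to B$ of degree $-2d$ lifting evaluation on the fundamental class. The pairing $\int xy$ is perfect. Let $\nu\in F\otimes_BF$ be the dual copairing, let $e\in F$ be the image of $\nu$ under multiplication, and set $\kappa_i(F)=\int e^{i+1}$. These constructions commute with change of the ring $B$.

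\begin{lemma}\label{lem:euler}
If $E\to X$ is a topological bundle with fiber $W$ and simply connected base, then $H^*(E)$ is a deformation over $H^*(X)$. Moreover $\int=\pi_!$, and $e$ is the vertical Euler class.
\end{lemma}

\begin{proof}
The vertical Euler class pushes forward to $\chi\neq0$. So the top and bottom rows of the Serre spectral sequence survive, and the sequence degenerates. The class of the diagonal in $E\times_XE$ acts as the identity correspondence, and therefore equals $\nu$. Its restriction to the diagonal is the Euler class.
\end{proof}

\subsection{Key source of the bundles}

Write $L_m$ for the Hirzebruch polynomials, and put $D=2d(g-2)$.

\begin{definition}
An integer is \emph{clear} if it is a multiple of $d$, or if its distance from every multiple of $d$ exceeds $5g$.
\end{definition}

\begin{theorem}\label{thm:realize}
Let $g\geq3$ and let $d\geq20g$ be odd. Let $F$ be a deformation over a finite-dimensional algebra $B$, and let $p_i\in F^{4i}$ for $i\geq1$. Assume that
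\begin{enumerate}
\item $B^j=0$ unless $j$ is clear and $j\leq D$;
\item $p_d=e^2$, and $p_i=0$ for $i>d$;
\item $\int L_m(p_1,\dots,p_m)=0$ for all $m$.
\end{enumerate}
Then there is a ring homomorphism $H^*(B\Diff W)\to B$ taking each $\kappa_i$ to $\kappa_i(F)$.
\end{theorem}

Conditions (2) and (3) hold for every smooth bundle with simply connected base. We call the equations in (3) the \emph{signature equations}. They cannot be ignored: if $p_1=\dots=p_{d-1}=0$, they force $\kappa_i(F)=0$ for all odd $i$. Section~\ref{sec:signature} shows that a better choice of the $p_i$ loses nothing.

\begin{proposition}\label{pro:algebra}
Let $g\geq3$. For all sufficiently large odd $d$, there are $B$, $F$ and $p_i$ satisfying the hypotheses of Theorem~\ref{thm:realize} and the following property. Every homogeneous polynomial of weight at most $g-2$ that vanishes on the classes $\kappa_i(F)$ lies in $\IFZ$.
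\end{proposition}

\subsection{An application: proof of Theorem~\ref{thm:main}}

By Proposition~\ref{pro:relations}, it suffices to show that a homogeneous element of $\ker\cK_d$ lies in $\IFZ$. In weights above $g-2$ this is Fact~\ref{fact:vanishing}, which also disposes of the case $g=2$. In the remaining weights it follows from Theorem~\ref{thm:realize} and Proposition~\ref{pro:algebra}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:faber}]
Part (3) follows from \cite{PP}. Part (1) follows from (3), Fact~\ref{fact:vanishing}, and the known evaluations in weight $g-2$ on $\mathcal M_g$; see \cite{Faber,Pan}.

For (2), condition \eqref{eq:FZrange} forces $3r>g$. Conversely, if $3r>g$, one of $\FZ(r,\emptyset)$ and $\FZ(r,(1))$ is a relation. Its coefficient of $\kappa_r$ is non-zero, because the non-constant coefficients of $\log\alpha$ and $\beta/\alpha$ are positive. This is Ionel's argument \cite{Ionel}.

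Part (4) is Faber's computer calculation of $\QQ[\kappa]/\IFZ$, reported in \cite{Pan}.
\end{proof}

\subsection{Outline of the proof of Theorem~\ref{thm:realize}}

The algebra map $B\to F$ is a rational model for a fibration with fiber $W$. We first turn it into a topological bundle with Pontryagin classes $p_i$, which requires condition (3). We then smooth that bundle, which requires condition (2). All remaining obstructions lie in degrees slightly below multiples of $d$, so condition (1) makes them vanish. The degrees $d$ and $2d$ need separate arguments.

\section{Obstruction theory argument}\label{sec:obstruction}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:realize}, and tensor all homotopy groups with $\QQ$.

\subsection{The lifting problem}

Let $\cH$, $\cT$ and $\cD$ be the rationalizations of the universal covers of $B\hAut(W)$, $B\Homeo(W)$ and $B\Diff(W)$. The space $\cH$ classifies fibrations with fiber $W_\QQ$ over simply connected spaces.

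Let $X$ be the rational space modeled by $B$ with zero differential. It is simply connected by condition (1). Since $F$ is free over $B$ and $W$ is formal, $B\to F$ models a fibration $E\to X$ with fiber $W_\QQ$. We must lift the resulting map $X\to\cH$ to $\cD$.

Call a map $Y\to Z$ \emph{tame} if $\pi_j(Z,Y)=0$ for every clear $j$ with $0<j\leq D$. Suppose $Y$ and $Z$ are simply connected rational spaces. Then every map $X\to Z$ lifts along a tame map, because the obstructions lie in the groups $H^j(X;\pi_j(Z,Y))$. We replace the auxiliary spaces below by their universal covers without comment. This is harmless, since $X$ is simply connected and positive clear integers exceed $5g$.

\subsection{The homotopy groups that we need}

\begin{fact}[Kupers--Randal-Williams]\label{fact:bands}
Let $\Phi$ be the homotopy fiber of the map $B\STop(2d)\to B\STop\times K(\mathbb Z,2d)$ given by stabilization and the Euler class. Then $\pi_i\Phi=0$ unless
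\[
(2k+2)d-4k\leq i\leq(2k+2)d-2k+2\quad\text{for some }k\geq2.
\]
\end{fact}

This combines \cite[Theorem C and Corollary D]{KRWdisc} with the improved upper bound in \cite[Corollary 7.3]{KRWlie}. In degrees $i\leq2dg$, a non-zero group $\pi_i\Phi$ therefore lies below a multiple of $d$ by at least $2$ and at most $4g$.

Let $W^\circ$ be the complement of an open disk in $W$, based at a point of its boundary. Let $\LL$ be the free Lie algebra on $H_d(W;\QQ)$, placed in degree $d-1$. Let $\omega\in\LL$ be the class of the boundary, and write $\Der_\omega\LL$ for the derivations that kill $\omega$.

\begin{fact}[{Berglund--Madsen \cite[\S5]{BM}}]\label{fact:haut}
In positive degrees, the homotopy groups at the identity of $\Map_*(W^\circ,W^\circ)$, $\hAut_\partial(W^\circ)$ and $\hAut_*(W)$ are $\Der\,\LL$, $\Der_\omega\LL$ and $\Der(\LL/\omega)$ respectively. In particular they vanish in degrees not divisible by $d-1$.
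\end{fact}

\begin{lemma}\label{lem:der}
The map $\Der_\omega\LL\to\Der(\LL/\omega)$ is onto in degree $d-1$. Its kernel in degree $2d-2$ is one-dimensional.
\end{lemma}

\begin{proof}
Lift a derivation of $\LL/\omega$ of degree $d-1$ to a derivation $\theta$ of $\LL$. Then $\theta(\omega)=[h,\omega]$ for some $h\in H_d(W;\QQ)$. Adding a multiple of the derivation $x\mapsto(h\cdot x)\,\omega$ makes this zero.

An element of the kernel in degree $2d-2$ has the form $\theta(x)=[\phi(x),\omega]$ for an endomorphism $\phi$ of $H_d(W;\QQ)$. The abelianization of the ideal $(\omega)$ is free of rank one over the enveloping algebra of $\LL/\omega$ \cite{Labute}. There the equation $\theta(\omega)=0$ says that $(1\otimes\phi)\omega$ is a multiple of $\omega$ in $H_d(W;\QQ)^{\otimes2}$. Hence $\phi$ is a scalar, and every scalar occurs.
\end{proof}

A framing of $W^\circ$ gives a derivative map
\begin{equation}\label{eq:derivative}
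\Homeo_\partial(W^\circ)\longrightarrow\Map_*(W^\circ,W^\circ)\times\Map_*(W^\circ,\Top(2d)).
\end{equation}
The following estimate is the embedding calculus computation of \cite{KRWdisc}, in the form that we need.

\begin{lemma}\label{lem:layers}
Let $Y$ be the homotopy fiber of \eqref{eq:derivative} over the identity. For $i\geq2$, we have $\pi_iY=0$ unless $r(d-2)-1\leq i\leq r(d-1)-1$ for some $r\geq1$.
\end{lemma}

\begin{proof}
Consider self-embeddings and self-immersions of $W^\circ$ that fix a disk $\partial_0\subset\partial W^\circ$. By isotopy extension and the Alexander trick, the source of \eqref{eq:derivative} is equivalent to a union of components of the space of topological embeddings. By immersion theory, the target is equivalent to the space of topological immersions. Lashof's theorem \cite{Lashof} then identifies $Y$, on basepoint components, with the fiber of the map from smooth embeddings to smooth immersions.

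Relative to $\partial_0$, the manifold $W^\circ$ has handle dimension $d\leq2d-3$. So the embedding calculus tower converges \cite{Weiss,GW}, and $Y$ is built from its layers of order $k\geq2$. The $k$th layer is a space of sections, and its group $\pi_i$ is built from subquotients of
\[
H^p\big((W^\circ)^k,\Delta\big)\otimes\pi_qZ_k,\qquad q-p=i.
\]
Here $\Delta$ consists of the tuples having two equal entries or an entry in $\partial_0$. The space $Z_k$ is the total fiber of the cube $R\mapsto W^\circ\vee\bigvee_RS^{2d-1}$, indexed by $R\subset\{1,\dots,k-1\}$.

The quotient $W^\circ/\partial_0$ is equivalent to a wedge of $d$-spheres. Filtering by diagonals shows that $p=jd+k-j$ with $1\leq j\leq k$. By the Hilton--Milnor theorem, $\pi_*Z_k$ consists of brackets involving each of the $k-1$ extra spheres. Hence $q=l(d-1)+1$ with $l\geq2(k-1)$. Setting $r=l-j$, we get $i=r(d-1)+1-k$ with $2\leq k\leq r+2$.
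\end{proof}

\subsection{From fibrations to topological bundles}

Consider the space that classifies a fibration as in $\cH$ together with classes $l_m$ of degree $4m$ on its total space, for all $m\geq1$. The pushforwards $\pi_!l_m$ define a map from this space to $\prod_{2m>d}K(\QQ,4m-2d)$. Let $\cH^L$ be the homotopy fiber. Then
\[
\pi_j\cH^L=\pi_j\cH\oplus\bigoplus_m H^{4m-j}(W^\circ).
\]

For a topological bundle over a simply connected base, the family signature theorem says that $\pi_!L_m=0$ \cite{RWsig}. So the $L$-classes of the vertical tangent microbundle define a map $\cT\to\cH^L$ over $\cH$.

\begin{proposition}\label{pro:tame}
The map $\cT\to\cH^L$ is tame.
\end{proposition}

\begin{proof}
Passing to the total spaces of the universal fibrations does not change the relative homotopy groups. Denote these total spaces by $\cT_*$ and $\cH^L_*$; they classify families with a section. Restricting the tangent microbundle and the classes $l_m$ to the section gives a square
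\[
\begin{array}{ccc}
\cT_*&\longrightarrow&\cH^L_*\\
\downarrow&&\downarrow\\
B\STop(2d)_\QQ&\longrightarrow&B\STop_\QQ\simeq\prod_mK(\QQ,4m).
\end{array}
\]
The bottom map is tame by Fact~\ref{fact:bands}; the Euler class contributes only in relative degree $2d+1$, which is not clear. On the vertical fibers, in degrees $j\geq2$, we obtain homomorphisms
\[
\varphi_j\colon\pi_jB\Homeo_\partial(W^\circ)\longrightarrow\pi_jB\hAut_*(W)\oplus\Pi_j,\qquad\Pi_j=H^d(W)\otimes\pi_{j+d}B\STop.
\]
The second component records the $L$-classes of a bundle over $S^j$. Fix a clear $j$ with $0<j\leq D$. The relative group in degree $j$ vanishes if $\varphi_j$ is onto and $\varphi_{j-1}$ is injective. We prove this for $j\neq2d$, and treat $j=2d$ last.

\smallskip
\emph{The case $j=d$.} By Morlet's disjunction lemma \cite[Chapter 3]{BLR} and the Alexander trick, the homeomorphisms and block homeomorphisms of $W^\circ$, relative to the boundary, have the same homotopy groups in degrees below $2d-5$. By surgery theory, the fiber of $B\widetilde{\Homeo}_\partial(W^\circ)\to B\hAut_\partial(W^\circ)$ has $i$th homotopy group $H^d(W)\otimes\pi_{i+d}(G/\Top)$. The $L$-classes identify this group with $\Pi_i$, so they split the long exact sequence. Thus
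\[
\pi_iB\Homeo_\partial(W^\circ)\cong\pi_iB\hAut_\partial(W^\circ)\oplus\Pi_i\qquad(2\leq i\leq d).
\]
Now $\varphi_d$ is onto by Lemma~\ref{lem:der}, and $\varphi_{d-1}$ is injective by Fact~\ref{fact:haut}.

\smallskip
\emph{The case $j\neq d$.} Lemma~\ref{lem:layers} gives $\pi_{j-2}Y=0$. Indeed, the bands in that lemma which meet our range lie below multiples of $d$ by at most $4g$, and by at least $3$ when $r\geq2$. So the derivative \eqref{eq:derivative} is onto on $\pi_{j-1}$ and injective on $\pi_{j-2}$.

The second component of $\varphi_i$ is the second component of the derivative, followed by the map
\[
H^d(W)\otimes\pi_{i+d}B\STop(2d)\longrightarrow\Pi_i.
\]
By Fact~\ref{fact:bands}, this map is onto for $i=j$ and injective for $i=j-1$. Fact~\ref{fact:haut} gives $\pi_jB\hAut_*(W)=0$, so $\varphi_j$ is onto. If $j\neq2d$, it also gives $\pi_{j-2}\Map_*(W^\circ,W^\circ)=0$, so $\varphi_{j-1}$ is injective.

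\smallskip
\emph{The case $j=2d$.} We have just seen that $\varphi_{2d}$ is onto, and that an element of $\ker\varphi_{2d-1}$ is determined by its derivation of $\LL$. This derivation kills $\omega$ and induces zero on $\LL/\omega$. So $\ker\varphi_{2d-1}$ has dimension at most one, by Lemma~\ref{lem:der}. The group $\pi_{2d}(\cH^L_*,\cT_*)$ is the quotient of this kernel by the image of the boundary map
\[
\partial\colon\QQ\cong\pi_{2d}B\STop(2d)\longrightarrow\pi_{2d-1}B\Homeo_\partial(W^\circ).
\]

It remains to show that $\partial\neq0$. Otherwise there is a bundle over $S^{2d}$ with a section along which the vertical Euler class is non-zero. Since $\pi_{2d}B\hAut_*(W)=0$, a multiple of this bundle is trivial as a fibration with section. By Lemma~\ref{lem:euler} it has the Euler class of the trivial bundle, which vanishes along a constant section. This is a contradiction.
\end{proof}

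\section{Remainder of the proof of Theorem~\ref{thm:realize}}\label{sec:smoothing}

By condition (3), the classes $l_m=L_m(p_1,\dots,p_m)\in F=H^*(E)$ define a lift of $X\to\cH$ to $\cH^L$. By Proposition~\ref{pro:tame}, it lifts further to $\cT$. The $L$-classes determine the Pontryagin classes, so the universal topological Pontryagin classes pull back to the given $p_i$. By Lemma~\ref{lem:euler}, the universal Euler class pulls back to $e\in F$.

Let $\cT'\to\cT$ classify trivializations, on the total space, of the classes $p_d-e^2$ and $p_i$ for $i>d$. Its fiber is $\Map(W,\prod_{i\geq d}K(\QQ,4i-1))$. Condition (2) lifts $X\to\cT$ to $\cT'$. These classes vanish on $BSO(2d)$, and a choice of trivializations there gives a map $\cD\to\cT'$ over $\cT$.

\begin{lemma}
The map $\cD\to\cT'$ is tame.
\end{lemma}

\begin{proof}
By smoothing theory \cite[Essay V]{KS}, the fiber of $B\Diff W\to B\Homeo W$ is a union of components of the space of sections of a $\Top(2d)/O(2d)$-bundle over $W$. On fibers over $\cT$, our map is induced by
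\[
\Top(2d)/O(2d)\longrightarrow\prod_{i\geq d}K(\QQ,4i-1).
\]
Since $H^*(BSO(2d))=\QQ[e,p_1,\dots,p_{d-1}]$, the homotopy fiber of this map is rationally $\Omega\Phi$. Hence $\pi_j(\cT',\cD)$ is built from subquotients of $H^k(W)\otimes\pi_{j+k}\Phi$ with $k\in\{0,d,2d\}$. These vanish for clear $j\leq D$, by Fact~\ref{fact:bands}.
\end{proof}

We therefore obtain a lift $X\to\cD$. By Lemma~\ref{lem:euler}, the composite $H^*(B\Diff W)\to H^*(\cD)\to B$ takes $\kappa_i$ to $\kappa_i(F)$. This proves Theorem~\ref{thm:realize}.\qed

\section{Relations from invariant theory}\label{sec:invariants}

\subsection{Gaussian expectations}\label{sec:wick}

It is convenient to check universal formulas on semisimple examples. A \emph{split algebra} is $\mathbb C^n$, with the coordinatewise product, together with an element $e=(e_1,\dots,e_n)$ having non-zero entries and $\sum1/e_i=0$. Set
\[
\int x=\sum x_i/e_i,\qquad\kappa_a=\int e^{a+1}=\sum e_i^a.
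\]
The copairing $\nu$ is diagonal with entries $e_i$, so its product is $e$. As functions of the split algebra, $\kappa_0=n,\kappa_1,\kappa_2,\dots$ are algebraically independent. So an identity in $\QQ[\kappa_0^{\pm1},\kappa_1,\dots]$ can be verified on split algebras and then specialized to $\kappa_0=\chi$.

The element
\begin{equation}\label{eq:o}
o=\frac e{\kappa_0}-\frac{\kappa_1}{2\kappa_0^2}
\end{equation}
satisfies $\int o=1$ and $\int o^2=0$. Every $x$ decomposes as
\[
x=w+vo+\bar x,\qquad w=\int ox,\quad v=\int x,\quad\bar x\in\{1,o\}^\perp.
\]

Let $\cP$ be the $\QQ$-algebra of functions of a split algebra and its element $x$ generated by $\kappa_0^{-1}$ and the functions $P_{a,k}=\int e^ax^k$ for $a,k\geq0$. Let $\bar\cP_n\subset\cP$ be the span, over $\QQ[\kappa_0^{\pm1},\kappa_1,\dots]$, of the products $\prod_b\int e^{a_b}\bar x^{k_b}$ with $\sum k_b=n$. Then $\cP$ is spanned by the elements $w^jv^kR$ with $R\in\bar\cP_n$.

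Write $\langle Q\rangle$ for the Gaussian expectation of $Q\in\cP$ with covariance $\nu$. For a monomial in the $P_{a,k}$, it is a sum over all pairings of the copies of $x$. A pairing is a graph with one vertex for each factor. Each of its components contributes a factor $\kappa_{h-1}$, where $h$ is the first Betti number of the component plus the sum of the exponents $a$ at its vertices. The covariance of $\bar x$ is $\bar\nu=\nu-o\otimes1-1\otimes o$.

\begin{definition}
Let $\cJ_g\subset\QQ[\kappa]$ be the span of the elements $\langle R\rangle$, specialized to $\kappa_0=\chi$, for $R\in\bar\cP_{2n}$ and $n\geq g+1$. It is a homogeneous ideal.
\end{definition}

\begin{proposition}\label{pro:airy}
We have $\cJ_g=\IFZ$.
\end{proposition}

The proof is in Appendix~\ref{sec:airy}.

\subsection{Proof of Proposition~\ref{pro:relations}}

We use the fiber powers of the universal bundle, and their diagonal classes $\nu_{ij}$ and $\nu_S$, as in \cite[\S5.4]{Gr}. Define $o$ by \eqref{eq:o}. On the power with points $1,\dots,2n,\star$, take integers $A_i$ and put
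\[
a=\sum_iA_i(\nu_{i\star}-o_\star).
\]
This class has even degree and pushes forward to zero when $\star$ is forgotten. Grigoriev's theorem \cite[Theorem 2.7]{Gr} gives $\pi_!(a^2)^{g+1}=0$. Up to a non-zero scalar, $\pi_!(a^2)$ is the class $\Omega_A$ of \cite[\S5.6]{Gr}. By definition, $\IRW$ is generated by the pushforwards of the products of $\Omega_A^{g+1}$ with polynomials in Euler, diagonal and kappa classes.

For $i\neq j$, the coefficient of $A_iA_j$ in $\pi_!(a^2)$ is $2\bar\nu_{ij}$, where $\bar\nu_{ij}=\nu_{ij}-o_i-o_j$. Suppose $n\geq g+1$. Extracting the coefficient of $A_1\cdots A_{2n}$ from $\pi_!(a^2)^n$ gives the relation
\[
\sum_{\text{pairings of }\{1,\dots,2n\}}\ \prod_{\{i,j\}}\bar\nu_{ij}=0.
\]
Partition the points into blocks $S_b$ of sizes $k_b$, multiply by $\prod_be^{a_b}\nu_{S_b}$, and push forward to the base. The rules of \cite[\S5.4]{Gr} evaluate a monomial in diagonal and Euler classes exactly as we evaluated a graph above. So the result is $\langle\prod_b\int e^{a_b}\bar x^{k_b}\rangle$. Thus $\cJ_g\subset\IRW\subset\ker\cK_d$, and Proposition~\ref{pro:airy} finishes the proof.\qed

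\subsection{The universal deformation}

Assume $g\geq3$. Write $H=H^d(W)$ and $H^*(W)=\QQ\oplus H\oplus\QQ o$, where $o$ is the orientation class. Let $V_\lambda$ be the irreducible representation of $\Sp=\Sp(H)$ indexed by a partition $\lambda$.

Let $\tilde A$ be the free graded commutative algebra on the coefficients of a graded symmetric trilinear form $c$ on $H\oplus\QQ o$, where $c(x,y,z)$ has degree $|x|+|y|+|z|-2d$. Its generators are the representations
\[
\Lambda^3H,\quad\Lambda^2H,\quad H,\quad\QQ\qquad\text{in degrees}\qquad d,\quad2d,\quad3d,\quad4d.
\]
Extend $c$ by letting $c(1,x,y)$ be the intersection pairing. Define a product on $\tilde A\otimes H^*(W)$ by $\int(xy)z=c(x,y,z)$, keeping the pairing constant.

Let $A$ be the quotient of $\tilde A$ by the associativity relations and by the relations $\int eh=0$ for $h\in H$. Then $F_A=A\otimes H^*(W)$ is an $\Sp$-equivariant deformation over $A$, and $o$ satisfies \eqref{eq:o}. The integer $d$ affects $A$ only by rescaling its grading.

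\begin{lemma}\label{lem:universal}
\begin{enumerate}
\item If $V_\lambda$ occurs in $A^{ad}$, then $|\lambda|\leq3a$. Moreover $A^d=V_{(1,1,1)}$.
\item Every polynomial that vanishes on the classes $\kappa_i(F_A)$ lies in $\cJ_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound in (1) holds for the generators, and hence for their products. The relations in degree $d$ are $\int eh=0$, and they remove the summand $H$ of $\Lambda^3H$.

For (2), regard $H$ as an odd vector space. Then its intersection form is symmetric and its dimension is $-2g=\chi-2$. By the first fundamental theorem of invariant theory, $\tilde A^{\Sp}$ is spanned by trivalent graphs. Each vertex is a copy of $c$, some legs carry $o$, and the other legs are joined in pairs by the copairing of $H$. By the second fundamental theorem, the linear relations among these graphs are spanned by the following sums: choose $2g+2$ legs, fix the pairing of the others, and sum over all pairings of the chosen legs.

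We can evaluate the same graphs in a split algebra, taking $c(x,y,z)=\int xyz$ and using $\{1,o\}^\perp$ in place of $H$. We then set $\kappa_0=\chi$. A sum of the kind just described evaluates to $\langle R\rangle$, where $R\in\bar\cP_{2g+2}$ is obtained by placing $\bar x$ on the chosen legs. So evaluation defines a linear map
\[
\mathrm{ev}\colon\tilde A^{\Sp}\longrightarrow\QQ[\kappa]/\cJ_g.
\]

Since $\Sp$ is reductive, the invariants in the defining ideal of $A$ are spanned by contractions of a defining relation with copies of $c$. Split algebras satisfy the defining relations, so these contractions evaluate to zero. Thus $\mathrm{ev}$ factors through $A^{\Sp}$.

Finally, we expand a monomial in the $\kappa_i(F_A)$ into graphs by writing $\nu=1\otimes o+o\otimes1+\bar\nu$. The same expansion holds in a split algebra, with a closed loop contributing $\kappa_0-2$ in both cases. So $\mathrm{ev}$ takes this monomial to the same monomial in the $\kappa_i$.
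\end{proof}

\section{Solving the signature equations}\label{sec:signature}

We keep the assumption $g\geq3$. Our plan is to adjoin to $A$ the coefficients of the Pontryagin classes, and then to impose the signature equations. The difficulty is that we need coefficients of odd degree. The equations then have nilpotent leading terms, which do not form a regular sequence. We show that the failure of regularity does not affect weights up to $g$.

\subsection{Adjoining odd variables}

Let $\Lambda$ be the free supercommutative $\RR$-algebra on the odd coordinates of finitely many vectors $\xi_a\in H\otimes\Lambda$ and on finitely many even variables $\rho_a$. Let $\Sp$ act so that all $\xi_a$ and $\rho_a$ are invariant. Give the coordinates of $\xi_a$ \emph{length} $1$ and give $\rho_a$ length $2$. Write $\Lambda_n$ for the part of length $n$, and set $G_{ab}=\int\xi_a\xi_b=G_{ba}$.

\begin{proposition}\label{pro:regular}
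Let $f_1,\dots,f_M$ be even elements of $(A\otimes\Lambda)^{\Sp}$. Suppose that $f_m\equiv\ell_m$ modulo $A^{>0}$, where the $\ell_m$ are linearly independent linear combinations of the $G_{ab}$ and $\rho_a$. If $x\in A^{a_0d}$ is invariant, $a_0\leq2g$, and $x$ lies in the ideal $(f_1,\dots,f_M)$, then $x=0$.
\end{proposition}

\begin{proof}
Let $C(a,n,\lambda)$ be the space of invariants in the tensor product of the $V_\lambda$-isotypic parts of $A^{ad}$ and $\Lambda_n$. Then $(A\otimes\Lambda)^{\Sp}$ is the direct sum of these spaces. If $C(a,n,\lambda)\neq0$, then $|\lambda|\leq n$ and $|\lambda|\leq3a$. Define its \emph{level} to be the pair
\[
(\psi,a),\qquad\psi=a+n+\tfrac23|\lambda|,
\]
and order levels lexicographically. Note that $n+|\lambda|\leq\psi$.

\smallskip
\emph{Step 1: leading terms.} Multiplication by $\ell_m$ takes $C(a,n,\lambda)$ to $C(a,n+2,\lambda)$, which has level $(\psi+2,a)$. We claim that multiplication by $f_m-\ell_m$ produces only strictly greater levels.

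A component of $f_m-\ell_m$ lies in some $C(a',n',\mu)$ with $a'\geq1$. Multiplying by it lowers $|\lambda|$ by at most $|\mu|$. So it raises $\psi$ by at least
\[
a'+n'-\tfrac23|\mu|\ \geq\ a'+\tfrac13|\mu|.
\]
This is at least $2$, because $a'=1$ forces $|\mu|=3$ by Lemma~\ref{lem:universal}. It also raises $a$, which proves the claim.

\smallskip
\emph{Step 2: syzygies.} When $k+n\leq2g$, the pairings form a basis of the invariants in $H^{\otimes k}\otimes H^{\otimes n}$. Hence, in lengths $n\leq2g-k$, the space $(H^{\otimes k}\otimes\Lambda)^{\Sp}$ agrees with a free module over the polynomial ring $\RR[G_{ab},\rho_a]$. A basis comes from the pairings that never join two of the $\xi_a$.

The $\ell_m$ are independent linear forms in this polynomial ring, so they have only Koszul syzygies in that range. The same is true on the $V_\lambda$-isotypic part of $\Lambda$ in lengths $n\leq2g-|\lambda|$, since $V_\lambda$ is a summand of $H^{\otimes|\lambda|}$.

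Consequently, suppose that $\sum\ell_m\bar y_m=0$, where all $\bar y_m$ have level $(\psi,a)$ and $\psi+2\leq2g$. Then $\bar y_m=\sum_k\ell_kz_{mk}$, with $z_{mk}=-z_{km}$ of level $(\psi-2,a)$.

\smallskip
\emph{Step 3: conclusion.} Write $x=\sum f_my_m$. By averaging, we may take the $y_m$ to be invariant. Let $(\psi,a)$ be the least level occurring in them, and let $\bar y_m$ be their components of that level. The element $x$ has level $(a_0,a_0)$.

If $(\psi+2,a)<(a_0,a_0)$, Step 1 gives $\sum\ell_m\bar y_m=0$. Choose $z_{mk}$ as in Step 2, and replace $y_m$ by $y_m-\sum_kf_kz_{mk}$. This leaves $\sum f_my_m$ unchanged and increases the least level. There are only finitely many levels below a given one, so eventually $(\psi+2,a)\geq(a_0,a_0)$.

At that point the terms $(f_m-\ell_m)y_m$ involve only levels above $(a_0,a_0)$, and the terms $\ell_my_m$ involve only lengths at least $2$. Neither has a component in $C(a_0,0,\emptyset)$. So $x=0$.
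\end{proof}

\subsection{The Hirzebruch polynomials}

Let $\eta(u)=\sum_{n\geq1}(-1)^{n-1}n^{-u}$. For $s\geq1$, let $\Theta_s$ be the linear operator on power series without constant term given by $\Theta_s(t^k)=\eta(2ks)\,t^k$. The product expansion
\[
\sqrt z\coth\sqrt z=\prod_{n\geq1}\Big(1+\frac{4z}{\pi^2n^2}\Big)^{(-1)^{n-1}}
\]
shows that the total Pontryagin class $p(t)=1+\sum p_it^i$ satisfies
\begin{equation}\label{eq:L}
\sum_{m\geq0}L_m\cdot(\pi^2t/4)^m=\exp\big(\Theta_1\log p(t)\big).
\end{equation}

\begin{lemma}\label{lem:generic}
A non-zero rational polynomial in $\eta_1,\dots,\eta_M$ takes a non-zero value at $\eta_k=\eta(2ks)$ for all sufficiently large $s$.
\end{lemma}

\begin{proof}
The value is a Dirichlet series in $s$, so it suffices to show that it is non-zero as a formal series. In the independent variables $x_p=p^{-2s}$, indexed by the primes, we have
\[
\eta(2ks)=(1-2x_2^k)\prod_p(1-x_p^k)^{-1}.
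\]
The Jacobian of the logarithms of these series, with respect to the variables of $M$ odd primes, has entries $kx_p^{k-1}/(1-x_p^k)$. The lowest term of its determinant is a non-zero multiple of a Vandermonde determinant. So the series are algebraically independent.
\end{proof}

Put $N=12g$. Take vectors $\xi_a$ for $4g\leq a<N$ and variables $\rho_a$ for $8g\leq a<N$, and let all other $\xi_a$ and $\rho_a$ be zero. Define
\[
P(t)=1-t^N+\sum_a(\xi_a+\rho_ao)\,t^a+e^2t^{N+1}\ \in\ (F_A\otimes\Lambda)[t].
\]

\begin{proposition}\label{pro:solution}
There is an $s_0$, depending only on $g$, with the following property. For $s\geq s_0$, the coefficients of $t^m$, $m\leq gN$, in $\int\exp(\Theta_s\log P)$ generate an ideal of $A\otimes\Lambda$ that contains no non-zero homogeneous invariant of $A$ of degree at most $2gd$.
\end{proposition}

\begin{proof}
Write $P=(1-t^N)(1+\delta)$ and $\eta_k=\eta(2ks)$. The factor $1-t^N$ contributes a unit of $\RR[[t]]$. So we may use the coefficients $f_m$ of $\int\exp(\Theta_s\log(1+\delta))$ instead. They are even and invariant. They vanish for $m<8g$, since $\int1=\int\xi_a=0$.

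Modulo $A^{>0}$, the algebra $F_A$ is $H^*(W)$, where $e^2=0$ and all triple products of positive-degree classes vanish. The coefficient of $t^i$ in $\delta$ becomes $\xi_{\bar i}+\rho_{\bar i}o$, where $\bar i$ is the remainder of $i$ modulo $N$. Hence $f_m$ reduces to
\[
\ell_m=\eta_m\rho_{\bar m}+\frac12\sum_{i+j=m}(\eta_i\eta_j-\eta_m)\,G_{\bar i\bar j}.
\]
By Proposition~\ref{pro:regular} and Lemma~\ref{lem:generic}, it suffices to prove that the $\ell_m$ with $8g\leq m\leq gN$ are linearly independent when the $\eta_k$ are indeterminates.

Different residue classes of $m$ involve different $G_{ab}$ and $\rho_a$, so we treat one class at a time. It consists of at most $g$ values $m_0,m_0+N,\dots$, where $8g\leq m_0<20g$. Put
\[
m_1=\begin{cases}m_0&\text{if }m_0\geq10g,\\m_0+N&\text{if }m_0<10g.\end{cases}
\]
Then $10g\leq m_1<22g$. So there are at least $g$ pairs $(a,b)$ with $4g\leq a<b<N$ and $a+b=m_1$. For such a pair, the coefficient of $G_{ab}$ in $\ell_{m_1+kN}$ is
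\[
\sum_{u+v=k}\eta_{a+uN}\,\eta_{b+vN}-(k+1)\,\eta_{m_1+kN}.
\]
The residues $a$ and $b$ arising from these pairs are all distinct, and differ from the residue of $m_1$. By specializing the $\eta_i$, we can therefore make these $g$ columns of coefficients arbitrary. So the forms $\ell_{m_1},\ell_{m_1+N},\dots$ are independent, already in the variables $G_{ab}$ that we selected.

If $m_1\neq m_0$, the remaining form $\ell_{m_0}$ involves none of the selected variables, and it contains $\rho_{m_0}$ with coefficient $\eta_{m_0}$. So it is independent of the others.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:algebra}}

It remains to place this solution in clear degrees. For large odd $d$, choose an integer $s$ such that
\begin{enumerate}
\item[(a)] $d/(N+3)\leq s\leq d/(N+2)$ and $s\geq s_0$;
\item[(b)] $4ks\not\equiv j\pmod d$ whenever $0<|k|\leq gN(N+1)$ and $0<|j|\leq5g$.
\end{enumerate}
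Each congruence in (b) has at most $|k|$ solutions $s$ modulo $d$. So the number of excluded values is bounded in terms of $g$, while the length of the interval in (a) tends to infinity with $d$. Hence $s$ exists for all large $d$. Put $h=d-(N+1)s$, so that $s\leq h\leq2s$.

Let $I$ be the set of integers $0<i<d$ of the form $as$ or $as+h$, with $0\leq a\leq N+1$. Let $S$ be the free graded commutative $\QQ$-algebra on the following generators, for $i\in I$:
\begin{itemize}
\item an element $q_i$ of degree $4i$;
\item if $i\geq4gs$, the coordinates of a vector $\xi'_i\in H\otimes S$, of degree $4i-d$;
\item if $i\geq8gs$, an element $\rho'_i$ of degree $4i-2d$.
\end{itemize}
In $F_A\otimes S$, set $p_i=q_i+\xi'_i+\rho'_io$ for $i\in I$, omitting the terms that are not defined. Set $p_d=e^2$, and let all other $p_i$ be zero. Let $B$ be the quotient of $A\otimes S$ by all the elements $\int L_m(p_1,\dots,p_m)$ and by everything of degree above $D$. Finally, let $F=F_A\otimes_AB$. Conditions (2) and (3) of Theorem~\ref{thm:realize} hold by construction.

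We check condition (1). Since $N\geq36$, we have $4gs\geq3d/10$ and $4s\leq d/5$. So every generator of $S$ has degree at least $4s$, and a monomial of degree at most $D$ contains at most $gN$ of them. As $h\equiv-(N+1)s\pmod d$, the degree of each generator is congruent modulo $d$ to $4ks$ for some $|k|\leq N+1$. The degrees of $A$ are multiples of $d$. By (b), every degree occurring in $B$ is clear.

Now forget the grading, except for parity. There is an $A$-algebra homomorphism $A\otimes S\to A\otimes\Lambda$ under which
\[
p(t)\longmapsto(1+t^h)\,P(t^s).
\]
Indeed, the right side has leading term $e^2t^d$, and its other non-constant terms have exponents in $I$. Their components in $H$ occur only for exponents at least $4gs$, and their components along $o$ only for exponents at least $8gs$. So we can send the generators of $S$ to the corresponding components.

By \eqref{eq:L}, this homomorphism takes $\sum_m(\pi^2t/4)^m\int L_m$ to a unit of $\RR[[t]]$ times the series $\int\exp(\Theta_s\log P)$ evaluated at $t^s$. If $\int L_m$ has degree at most $D$, then $m\leq d(g-1)/2\leq gNs$. So each such $\int L_m$ maps into the ideal of Proposition~\ref{pro:solution}.

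Suppose that a homogeneous polynomial of weight at most $g-2$ vanishes on the $\kappa_i(F)$. Its value on the $\kappa_i(F_A)$ is an invariant $x\in A$ of degree at most $D$ that maps to zero in $B$. Thus $x$ lies in the ideal of $A\otimes S$ generated by the $\int L_m$ of degree at most $D$. Applying our homomorphism and Proposition~\ref{pro:solution} gives $x=0$. By Lemma~\ref{lem:universal} and Proposition~\ref{pro:airy}, the polynomial lies in $\IFZ$.\qed

\appendix
\section{Airy integrals and the Faber--Zagier relations}\label{sec:airy}

We prove Proposition~\ref{pro:airy} by computing one formal integral in two ways. It is classical that $\alpha$ and $\beta$ come from the asymptotics of the Airy integral; see \cite{BJP}. The idea of viewing the relations as a cancellation of poles appears in \cite{PPZ,Janda}. We use the notation of Section~\ref{sec:wick}.

Let $u$ be a variable and put $y=u^2$. Write $\langle\,\cdot\,\rangle_u$ for the Gaussian expectation over an element $b$ of a split algebra, with covariance $\nu/2u$. For $Q\in\cP$, define
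\[
Z[Q]=u^{-\kappa_0/2}\Big\langle Q(u+b)\,\exp\Big(-\tfrac13\int b^3\Big)\Big\rangle_u .
\]
Up to a constant, this is the formal Laplace expansion of the integral of $Q(x)\exp\int(yx-x^3/3)$ at the critical point $x=u$. The critical value is zero because $\int1=0$. After setting $\kappa_0=\chi$, the prefactor is $u^{g-1}$ and $Z[Q]\in\QQ[\kappa]((u^{-1}))$.

Let $\mathcal Z\subset\QQ[\kappa]$ be the span of the coefficients of $y^{-1},y^{-2},\dots$ in all the series $Z[Q]$. We will show that $\IFZ=\mathcal Z=\cJ_g$.

Differentiation under the integral sign and integration by parts give
\begin{align}
Z[vQ]&=\partial_yZ[Q],\label{eq:dy}\\
Z[P_{a,k+2}\,Q]&=y\,Z[P_{a,k}\,Q]+Z[kP_{a+1,k-1}\,Q+D_{a,k}Q].\label{eq:parts}
\end{align}
Here $D_{a,k}$ is the derivation of $\cP$ taking $P_{a',l}$ to $lP_{a+a',k+l-1}$.

\subsection{The first computation: $\mathcal Z=\IFZ$}

For a partition $\sigma$ as in Section~\ref{sec:FZ}, let $Q_\sigma\in\cP$ be the coefficient of $z^\sigma$ in
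\[
\prod_i\Big(1+\sum_{a\geq1}e_i^az_{3a}+\sum_{a\geq0}e_i^ax_i\,z_{3a+1}\Big).
\]
The expectation factors over the coordinates $b_i$, which have variance $e_i/2u$. Put $\tau=1/(576u^3)$. Expanding the exponential and taking Gaussian moments gives
\[
\big\langle\exp(-b_i^3/3e_i)\big\rangle_u=\alpha(e_i\tau),\qquad
\big\langle(u+b_i)\exp(-b_i^3/3e_i)\big\rangle_u=-u\,\beta(e_i\tau).
\]
In a split algebra we have $\exp\gamma=\prod_i\Psi(e_it,z)$. It follows that, for a non-zero rational number $c_\sigma$,
\[
Z[Q_\sigma]=c_\sigma\sum_r576^{-r}\,\FZ(r,\sigma)\,u^{g-1+|\sigma|-3r}.
\]
By \eqref{eq:FZrange}, the coefficients of the negative powers of $y$ in these series span $\IFZ$.

The property that all such coefficients lie in $\IFZ$ is preserved by $\partial_y$ and by multiplication by $y$. We prove it for $Z[Q]$, where $Q$ is a monomial in the $P_{a,k}$, by induction first on the degree in $x$ and then on the number of factors other than $\kappa_0$.

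If $Q$ has a factor $P_{a,k}$ with $k\geq2$, then \eqref{eq:parts} lowers the degree. If it has a factor $P_{0,1}=v$, then \eqref{eq:dy} does so. Otherwise $Q$ is a multiple of some $Q_\sigma$, plus monomials of the same degree with fewer factors. This completes the induction, and so $\mathcal Z=\IFZ$.

\subsection{The second computation: $\mathcal Z=\cJ_g$}

Let $C=\frac13\int(x-w)^3\in\cP$. It is unchanged when a constant is added to $x$. So the exponents of $u$ in $Z[QC^l]$ are at most $-3l/2$ plus a constant depending on $Q$. We may therefore apply $Z$ term by term to $Q\exp(\pm C)$. In particular, $\mathcal Z$ is also spanned by the coefficients of the negative powers of $y$ in the series $Z[Q\exp C]$.

When $x=u+b$, write $b=\zeta+vo+\bar x$, so that $w=u+\zeta$. Then
\[
\tfrac13\int b^3=\zeta^2v+\zeta\int\bar x^2+C.
\]
The pair $(\zeta,v)$ is independent of $\bar x$, and
\[
\langle\zeta^2\rangle_u=\langle v^2\rangle_u=0,\qquad\langle\zeta v\rangle_u=1/2u.
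\]
For any power series $\phi$, it follows that $\langle v^l\phi(\zeta)\rangle_u=(2u)^{-l}\phi^{(l)}(0)$, and hence that $\langle\phi(\zeta)\exp(-\zeta^2v)\rangle_u=\phi(0)$.

Let $R\in\bar\cP_{2n}$. Taking the expectation over $\bar x$ first, we get
\[
Z[w^jR\exp C]=u^{g-1}\Big\langle(u+\zeta)^jR\,\exp\Big(-\zeta^2v-\zeta\int\bar x^2\Big)\Big\rangle_u=2^{-n}\langle R\rangle\,u^{g-1+j-n}.
\]
Elements $R$ of odd degree give zero. Together with \eqref{eq:dy}, this yields
\[
Z[v^kw^jR\exp C]=2^{-n}\langle R\rangle\,\partial_y^k\big(u^{g-1+j-n}\big).
\]

If $n\leq g$, the exponent $g-1+j-n$ is odd or non-negative, so no negative integer power of $y$ occurs. Thus $\mathcal Z\subset\cJ_g$. If $n\geq g+1$, take $k=0$ and choose $j\in\{0,1\}$ to make the exponent even. It is then negative, so $\langle R\rangle\in\mathcal Z$. Thus $\cJ_g\subset\mathcal Z$.\qed

\end{document}
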